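\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}

\title[The Schr\"odinger maximal estimate over thin sets of times]{The sharp condition for the Schr\"odinger maximal estimate over thin sets of times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, up to the endpoint, the regularity required in Carleson's problem when the times are restricted to sets of a given Assouad dimension $d$. For $n\ge2$, we prove that $s\ge\frac{d(n-1+d)}{2(n-1+2d)}$ is necessary for almost everywhere convergence of all data in $H^s(\R^n)$ along a $d$-dimensional Cantor set, and that any larger $s$ is sufficient for every set of Assouad dimension $d$.
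\end{abstract}
\maketitle

\section{Introduction}

Let $u=e^{it\Delta}u_0$ solve $i\partial_tu+\Delta u=0$ on $\R^{n+1}$, and let $E\subset[0,1]$ accumulate at zero. Carleson's problem along $E$ asks for the exponents $s>0$ such that
\begin{equation}\label{conv}
\lim_{E\ni t\to0}u(x,t)=u_0(x),\qquad\text{a.e. }x\in\R^n,\qquad\forall\,u_0\in H^s.
\end{equation}
When $E=[0,1]$ and $n=1$, the answer is $s\ge1/4$, by Carleson \cite{C} and Dahlberg and Kenig \cite{DK}. In higher dimensions, Luc\`a and Rogers \cite{LR} proved that $s\ge\frac{n}{2(n+2)}$ is necessary, and Bourgain \cite{B} raised this to $s\ge\frac n{2(n+1)}$. Larger exponents are sufficient, by Du, Guth and Li \cite{DGL} and Du and Zhang \cite{DZ}, and the endpoint has been announced by OpenAI \cite{O}.

What remains to be improved in these necessary conditions is the hypothesis that every time is available. Sequences, and sets with given covering numbers, were studied in \cite{SS,DS,LWY,CKKL}. The counterexamples that go beyond that of Dahlberg and Kenig use long arithmetic progressions of times, which have Assouad dimension one. Recall that $\dim_AE\le d$ if, for all $\eps>0$,
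\begin{equation}\label{assouad}
E\cap I\ \text{ is covered by }\ C_\eps(|I|/\rho)^{d+\eps}\ \text{ intervals of length }\rho
\end{equation}
whenever $I$ is an interval and $0<\rho\le|I|\le1$. For such sets we are aware only of the sufficient condition $s>\min\{\frac d2,\frac n{2(n+1)}\}$.

Here we find the sharp exponent, which is
$$
s_n(d):=\frac d2\,\max\Big\{\frac{n-1+d}{n-1+2d},\ \frac n{n+2d}\Big\}.
$$
The first term is the larger when $n\ge2$, and $s_n(1)=\frac n{2(n+1)}$. By a \emph{Cantor set of dimension $d$} we mean a set $\{\sum_{j\ge1}\epsilon_jb^{-j}:\epsilon_j\in D_j\}$, where $b\ge2$ is an integer, $0\in D_j\subset\{0,\dots,b-1\}$ and $\prod_{i<j\le i'}\#D_j\simeq b^{d(i'-i)}$. These exist for all $0<d\le1$ and have Assouad dimension $d$. They include $[0,1]$ and the middle-thirds set.

\begin{corollary}\label{cor}
Let $n\ge1$ and $0<d\le1$. If \eqref{conv} holds for a Cantor set of dimension $d$, then $s\ge s_n(d)$. If $s>s_n(d)$, then \eqref{conv} holds whenever $\dim_AE\le d$.
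\end{corollary}

This follows from the next theorem. The second part follows by density, which also serves to define $u$. The first follows from the Niki\v sin--Stein principle \cite{N,St}, since our examples contradict the weak-type estimate along a sequence of times.

\begin{theorem}\label{main}
Let $n\ge1$ and $0<d\le1$, and consider the estimate
\begin{equation}\label{max}
\Big\|\sup_{t\in E}|e^{it\Delta}f|\Big\|_{L^2(B(0,1))}\le C\|f\|_{H^s(\R^n)}
\end{equation}
for Schwartz functions $f$.
\begin{itemize}
\item[(i)] If \eqref{max} holds for a Cantor set $E$ of dimension $d$, then $s\ge s_n(d)$.
\item[(ii)] If $\dim_AE\le d$, then \eqref{max} holds for all $s>s_n(d)$.
\end{itemize}
\end{theorem}

The quasi-Assouad dimension $\dim_{qA}$ is defined by allowing an additional factor $\rho^{-\eps}$ in \eqref{assouad}. This small change alters the answer.

\begin{theorem}\label{quasi}
Let $0<d\le\frac n{n+2}$. There is a set $E$ with $\dim_{qA}E\le d$ for which \eqref{max} implies $s\ge d/2$. On the other hand, \eqref{max} holds for all $s>d/2$ whenever $\dim_{qA}E\le d$.
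\end{theorem}

In particular, the conclusion $s\ge\frac n{2(n+2)}$ of \cite{LR} requires only a set of times of quasi-Assouad dimension $\frac n{n+2}$, and no smaller dimension will do. We do not decide the endpoint $s=s_n(d)$, nor the quasi-Assouad problem for $\frac n{n+2}<d<1$.

The examples for (i) are the travelling lattice solutions of \cite{BBCRV,LR,LR2}, observed at fewer times. For Theorem~\ref{quasi} the lattice is replaced by polynomials in a large base with small digits, a device familiar from projection theory; see \cite{OR}. Most of the work is in (ii). From a solution that is too large we extract a random line and study its entropy at all scales. Typically the position of the line is almost invariant under products of times and directions. Sums of times from a set of Assouad dimension $d$ have $1/d$ times the dimension of the times themselves, and a sum-product theorem then forces the positions to spread.

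The closest work in method is that of Zhao and Zhao \cite{ZZ} on fractal measures in two spatial dimensions. Paths of wave packets, two-parameter tubes, summation along antidiagonals and the use of Macbeath's addition theorem all appear there. We also use local entropy averages in the spirit of \cite{HS}, and the induction on dimension of \cite{BD,DZ}.

We write $e(x)=e^{2\pi ix}$. After dilating space, we may take a \emph{solution} to be $F(x,t)=\int e(x\cdot\xi-t|\xi|^2/2)\widehat f(\xi)\,d\xi$. Planes are affine unless we say otherwise.

\section{The exponential sum lemma}

Until Section~\ref{suff} we fix an integer $L\ge2$ and suppose that $L^d$ is an integer. A set $T\subset\Z\cap[0,L^m)$ is \emph{regular} if it is nonempty and each $L$-adic subinterval of $[0,L^m)$ of length at least $L$ that meets $T$ has exactly $L^d$ children that meet $T$.

Let $\delta=L^{-m}$. We write $\mathcal T(\tau,\eta)$ for the probability measures $\sigma$ on $\delta(T+[0,1))$, for some regular $T$, such that
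$$
\sigma(I')\le\delta^{-\eta}(|I'|/|I|)^{d\tau}\sigma(I)
$$
for all $L$-adic $I'\subset I\subset[0,1)$ with $|I'|\ge\delta$. A probability measure $\mu$ on a bounded set is \emph{$\nu$-diffuse in a $k$-plane} if it is supported within $O(\delta)$ of that plane, and the $\rho$-neighbourhood of each $l$-plane has measure at most $\delta^{-\eta}\rho^{\nu(k-l)}$, for $l<k$ and $\delta\le\rho\le1$. We write $\mathcal M(j,\nu,\eta)$ for the convex hull of the measures on $[0,1]^n$ that are $\nu$-diffuse in some plane of dimension at least $j$. Finally set
$$
\Phi_{\sigma,\mu}(\zeta)=\iint\big|\widehat\sigma\big((\xi-\xi')\cdot\zeta/\delta\big)\big|^2\,d\mu(\xi)\,d\mu(\xi').
$$

\begin{lemma}\label{key}
Let $\mathcal J\subset\{1,\dots,n\}$, let $\nu_j,\tau_j\in(0,1]$ for $j\in\mathcal J$, and let $\kappa>0$. Let $b_i$ be the maximum of $\min\{1,\nu_j+\tau_j\}$ over $j\in\mathcal J$ with $j\ge i$, or zero if there is no such $j$. Then there is $\eta>0$ such that, for small $\delta$, all $\sigma_j\in\mathcal T(\tau_j,\eta)$ and all $\mu_j\in\mathcal M(j,\nu_j,\eta)$,
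$$
\big|\{\zeta\in B(0,1):\Phi_{\sigma_j,\mu_j}(\zeta)\ge\delta^\eta\ \ \forall j\in\mathcal J\}\big|\le\delta^{\,b_1+\dots+b_n-\kappa}.
$$
\end{lemma}

We will use two known theorems, in the following forms.

\smallskip\noindent
\emph{Orponen, de Saxc\'e and Shmerkin} \cite[Theorem 1.5]{OSS}. If $s_1,s_2,s_3\in(0,1]$ have sum greater than one, there is $\eps>0$ such that the following holds for small $\delta$. If the probability measures $\mu_i$ on $[-1,1]$ satisfy $\mu_i(B(x,\rho))\le\delta^{-\eps}\rho^{s_i}$ for $\rho\ge\delta$, then $|\int e(x_1x_2x_3/\delta)\,d\mu_1d\mu_2d\mu_3|\le\delta^\eps$.

\smallskip\noindent
\emph{Shmerkin} \cite[Theorem 2.1]{Sh}. Given $\eps>0$ and $D_0$, there are $D\ge D_0$ and $\eps'>0$ with the following property. Let $m$ be a large multiple of $D$, and let the probability measures $\mu,\sigma$ on $2^{-m}\Z\cap[0,1)$ satisfy $\|\mu*\sigma\|_{\ell^2}\ge2^{-\eps'm}\|\mu\|_{\ell^2}$. Then, after translations, there are $A\subset\supp\mu$ and $B\subset\supp\sigma$ such that $\|\mu|_A\|_{\ell^2}\ge2^{-\eps m}\|\mu\|_{\ell^2}$, $\mu$ is constant on $A$ up to a factor of two, and $\sigma(B)\ge2^{-\eps m}$. Moreover, at each generation of the $2^D$-adic tree, either $B$ does not branch, or each interval meeting $A$ has at least $2^{(1-\eps)D}$ children meeting $A$.

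\smallskip
We also need to differentiate superadditive functions. Let $Q$ be superadditive on intervals with dyadic rational endpoints, with $0\le Q(I)\le C|I|$. Then for almost every $u$ there is a number $Q'(u)$ such that
\begin{equation}\label{diff}
Q(I)=Q'(u)|I|+o(\eps)\quad\text{uniformly for }I\subset[u-\eps,u+\eps].
\end{equation}
Indeed, the infimum $Q_0(I)$ of $\sum Q(I_i)$ over partitions of $I$ is additive and Lipschitz, so Lebesgue's theorem applies to it. The difference $Q-Q_0$ is nonnegative and superadditive, with arbitrarily small sums over partitions, so its derivative vanishes almost everywhere by Vitali's covering theorem.

\begin{lemma}\label{flat}
Given $\kappa>0$ there are $N$ and $\eta>0$ such that the following holds for small $\delta$. Let $\sigma\in\mathcal T(\tau,\eta)$, and let $\sigma_I$ be its normalised restriction to an $L$-adic interval $I$, rescaled to $[0,1)$. Then $\sigma_I^{*N}(I')\le\delta^{-\kappa}|I'|^\tau$ for all intervals with $|I'|\ge\delta/|I|$.
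\end{lemma}

\begin{proof}
We may suppose that $|I'|\le\delta^\kappa$. Round $\sigma_I$ to a scale $2^{-m}\simeq|I'|$, and contract by a fixed power of two so that the convolutions below live in $[0,1)$. The norms $\|\sigma_I^{*j}\|_{\ell^2}$ decrease and are at least $2^{-m/2}$, so Shmerkin's hypothesis holds with $\mu=\sigma_I^{*j}$ for some $j\le1/\eps'$. Then $\#B\gtrsim\delta^\eta2^{(d\tau-\eps)m}$. By regularity $B$ branches by a factor $O(2^{dD})$ at most, so it must branch at a proportion at least $\tau-\kappa/4$ of the generations, if $\eps$, $1/D_0$ and $\eta$ are small enough. It follows that $\|\mu*\mu\|_{\ell^\infty}\le\|\mu\|_{\ell^2}^2\le2^{2\eps m+1}/\#A\le2^{-(\tau-\kappa/2)m}$. Further convolutions preserve this bound.
\end{proof}

In the rest of the section we argue along sequences $\delta\to0$ with $\eta=o(1)$, passing to subsequences freely. We write $A\lessapprox B$ if $A\le\delta^{-o(1)}B$. A set is \emph{large} if its measure is $\gtrapprox1$, and $\mu$ is \emph{$\alpha$-Frostman} if $\mu(B(x,\rho))\lessapprox\rho^\alpha$ for $\rho\ge\delta$. Fix $\tau>0$ and put $\lambda=1-\tau$.

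Let $\sigma\in\mathcal T(\tau,o(1))$, and let $\mu,\pi$ be probability measures on bounded subsets of $\R^k$. The triple is \emph{biased} if
$$
\E\,e\big((t-t')(\xi-\xi')\cdot(\zeta-\zeta')/\delta\big)\gtrapprox1,
$$
where the six variables are independent, with laws $\sigma$, $\mu$ and $\pi$ in pairs. The left-hand side is nonnegative, translation invariant, and convex in each measure. Thus if one measure is written as a mixture, a large set of its components give biased triples. In particular, by restricting $\sigma$ to an interval and rescaling, we may replace $\delta$ by $\delta^c$ for any $c\in(0,1)$.

Since $\Phi_{\sigma,\mu}$ is positive definite and equals one at the origin,
\begin{equation}\label{CS}
\E\,\Phi_{\sigma,\mu}(\zeta-\zeta')\ge\big(\E\,\Phi_{\sigma,\mu}(\zeta-\zeta_0)\big)^2\quad\text{for all }\zeta_0.
\end{equation}
Hence a biased triple has a $\pi$-large set such that \emph{every} probability measure on that set gives a biased triple. The same is true of $\mu$.

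Call $S\subset\R$ \emph{sparse} if each interval of length $r$ contains $\lessapprox(r/\rho)^\lambda$ points of any $\rho$-separated subset of $S$, for $\delta\le\rho\le r\le1$. Then
\begin{equation}\label{sparse}
\{s:|\widehat\sigma(s/\delta)|\gtrapprox1\}\ \text{ is sparse.}
\end{equation}
To see this, split $\sigma$ over the $L$-adic intervals $I$ of length $\simeq\delta/\rho$. By convexity it suffices to bound $\sum_s|\widehat{\sigma_I}(|I|s/\delta)|^{2N}$ over the separated points. By the large sieve this is at most a constant times $(r/\rho)\sup_{|I'|=\rho/r}\sigma_I^{*N}(I')$, and we apply Lemma~\ref{flat} with $\kappa$ arbitrarily small.

A vector $v$ is \emph{$\pi$-thin} if $|v|\lessapprox1$ and $v\cdot\supp\pi$ is sparse. A \emph{thin basis} of a subspace consists of thin vectors whose wedge product has size $\gtrapprox1$. We find thin vectors as follows.

\smallskip\noindent
$(*)$ \emph{Let $\R^k=V\oplus Y\oplus W$ be an orthogonal splitting, and let the triple be biased. Suppose that, for all but a negligible set of $\delta$-slabs parallel to $V\oplus Y$, the restriction of $\mu$ to the slab has a $c$-Frostman projection to $Y$, where $c>0$. Then we can restrict $\pi$ to a large set, keeping the triple biased, so that there is a $\pi$-thin $v\in V\oplus Y$ with $|v_Y|\gtrapprox1$.}

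\smallskip
Here negligible means of measure smaller than any prescribed $\delta^{o(1)}$. For the proof, first restrict $\pi$ to the large set given by \eqref{CS}. Then choose a slab that satisfies the hypothesis and gives a biased triple. We can fix $v=\xi-\xi'$, with $\xi,\xi'$ in this slab, and a point $\zeta'$, such that $|v_Y|\gtrapprox1$ and $|\widehat\sigma(v\cdot(\zeta-\zeta')/\delta)|\gtrapprox1$ for a large set of $\zeta$. Restrict $\pi$ to this set and use \eqref{sparse}. The component $v_W=O(\delta)$ can be discarded.

\begin{lemma}\label{sum}
Let $(\sigma,\mu,\pi)$ be biased, with $\mu$ being $\alpha$-Frostman and $\pi$ being $\beta$-Frostman. If $\R^k$ has both a $\mu$-thin basis and a $\pi$-thin basis, then $\alpha+\beta\le k\lambda$.
\end{lemma}

\begin{proof}
The thin bases give $\alpha,\beta\le k\lambda$, so we may suppose that $\alpha,\beta>0$. When $k=1$, Jensen's inequality gives $\E|\widehat\sigma((\xi-\xi')(\zeta-\zeta')/\delta)|^{2N}\gtrappr1$ for each $N$. By Lemma~\ref{flat} and the theorem of \cite{OSS}, applied after a bounded dilation, this forces $\tau+\alpha+\beta\le1$. We now induct on $k$. If the lemma fails for some $k\ge2$, we may suppose by symmetry that $\alpha>\lambda$.

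Fix an orthogonal splitting $V\oplus Y\oplus W$. We claim that we can pass to a biased, rescaled piece of the triple, with the same thin vectors, for which there are $\alpha_V,\alpha_Y,\alpha_W\ge0$ with sum $\alpha'\ge\alpha$ such that:
\begin{itemize}
\item[(a)] $\mu$ is $\alpha'$-Frostman and its projection to $W$ is $\alpha_W$-Frostman;
\item[(b)] on all but a negligible set of $\delta$-tubes parallel to $V$, the normalised restriction of $\mu$ is $\alpha_V$-Frostman;
\item[(c)] the hypothesis of $(*)$ holds with $c=\alpha_Y$, if this is positive.
\end{itemize}
At the same time we can arrange the corresponding statements for $\pi$, with $V$ and $W$ interchanged.

For this, consider the grids of boxes with sides $\delta^{s_1},\delta^{s_2},\delta^{s_3}$ along $V,Y,W$. By pigeonholing, for a slowly growing set of $s=(s_1,s_2,s_3)$, we pass to a large biased part of $\mu$ which meets $\lessapprox\delta^{-h(s)}$ boxes and gives each of them measure $\lessapprox\delta^{h(s)}$. As $h$ is a limit of entropies, it is Lipschitz and submodular. Thus the functions of $[s,s']$ given by
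$$
h(s,s',s')-h(s,s,s)\quad\text{and}\quad h(s,s,s')-h(s,s,s)
$$
are superadditive. Since $h(s,s,s)\ge\alpha s$, there is $s_0<1/3$ at which both satisfy \eqref{diff} and $h(s,s,s)$ has derivative $\alpha'\ge\alpha$. Choose $s_0'$ for $\pi$ in the same way. Restrict $\mu$ and $\pi$ to typical cubes of sides $\delta^{s_0}$ and $\delta^{s_0'}$, and $\sigma$ to an interval of length $\delta^{1-s_0-s_0'-\eps}$, keeping the triple biased. Rescale, and let $\eps\to0$ slowly. At the new scale $\delta^\eps$ we have, for $s\le s'$,
$$
h(s,s',s')=\alpha's+(\alpha'-\alpha_V)(s'-s),\qquad h(s,s,s')=\alpha's+\alpha_W(s'-s),
$$
for some $\alpha_V,\alpha_W\ge0$ with $\alpha_V+\alpha_W\le\alpha'$. This gives (a) and (b). Submodularity gives
$$
h(0,s,1)-h(0,0,1)\ge h(s,s,1)-h(s,s,s)+h(0,s,s)-h(0,0,1)=\alpha_Ys,
$$
which is (c).

We now construct $V$ with a $\pi$-thin basis and $W$ with a $\mu$-thin basis, starting from $V=W=\{0\}$ and applying the claim before each step. By $(*)$ we can enlarge $V$ if $\alpha_Y>0$, and symmetrically we can enlarge $W$ if $\beta_Y>0$. First enlarge $W$ to a line, which is possible as $\beta>0$. Then $\alpha_V=0$ and $\alpha_W\le\lambda<\alpha$, so we can enlarge $V$. Continue until $\alpha_Y=\beta_Y=0$. Both $V$ and $W$ are then nonzero and proper.

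Restrict $\mu$ to a tube as in (b), keeping the triple biased, and project both measures to $V$. The phase changes by $O(1)$, which becomes negligible on replacing $\delta$ by $\delta^{1/2}$. The space $V$ has a $\pi$-thin basis by construction. It also has a thin basis for the restricted $\mu$, selected from the projections of the original basis by the Cauchy--Binet formula. By induction $\alpha_V+\beta_V\le\lambda\dim V$, and symmetrically $\alpha_W+\beta_W\le\lambda\dim W$. Adding these gives $\alpha+\beta\le k\lambda$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{key}]
Suppose that the bound fails along a sequence with $\eta,\delta\to0$. Put $g_l=1-b_{n+1-l}+\frac\kappa{2n}$, which is nonincreasing in $l$. The set contains a $\delta$-separated subset $\Gamma$ with $\#\Gamma\gtrsim\delta^{-\sum g_l-\kappa/2}$. Among rectangular boxes $P$ with sides $2\ge r_1\ge\dots\ge r_n\ge\delta$, choose one that maximises $\#(\Gamma\cap P)\prod_l(\delta/r_l)^{g_l}$ up to a factor of two. The maximum is $\gtrsim\delta^{-\kappa/2}$. Thus, along a subsequence, there are $l\ge1$ and $c>0$ such that $r_l\gtrapprox r_1$ and $r_{l+1}\le\delta^cr_1$, where $r_{n+1}:=\delta$.

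Let $\pi$ be the uniform measure on $\Gamma\cap P$, translated and dilated by $1/r_1$. Comparing $P$ with its sub-boxes shows that, at scale $\delta^c$, it is $g_l$-diffuse in an $l$-dimensional subspace $W$. In particular $g_l\le1$. Hence there is $j\in\mathcal J$ with $j+l>n$ and
\begin{equation}\label{toobig}
g_l+\nu_j+\tau_j>1.
\end{equation}
By \eqref{CS} the triple $(\sigma_j,\mu_j,\pi)$ is biased, with $\delta/r_1$ in place of $\delta$ in the phase. By convexity and translation, we may suppose that $\mu_j$ is $\nu_j$-diffuse in a subspace $V$ of dimension at least $j$.

As $V\cap W\ne\{0\}$, the inner product on $V\times W$ has a singular value equal to one. After decreasing $c$, there is $k\ge1$ such that $k$ of the singular values are $\gtrapprox1$ and the others are at most $\delta^c$. Restrict $\sigma_j$ so that the scale in the phase becomes $\delta^{c/2}$. The small singular values, and the components orthogonal to $V$ and $W$, then change the phase by $O(\delta^{c/2})$. Projecting to the first $k$ singular directions, we obtain a biased triple whose measures are $\nu_j$-diffuse and $g_l$-diffuse in $\R^k$. Repeated use of $(*)$, with trivial third summand, provides thin bases for both. Lemma~\ref{sum} now gives $k\nu_j+kg_l\le k(1-\tau_j)$, contradicting \eqref{toobig}.
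\end{proof}

\section{The wave packet lemma}\label{wave}

Put $p_r=2+4d/r$. We say that $\mathrm D(r)$ holds if
\begin{equation}\label{dec}
\sum_{t\in T}\Big\|\sum_{\theta\in\Theta}F_\theta(\cdot,t)\Big\|_{p_r}^{p_r}\lesssim_\eps K^{2d+\eps}(\#\Theta)^{2d/r}\sum_{\theta\in\Theta}\|F_\theta(\cdot,0)\|_{p_r}^{p_r}
\end{equation}
whenever $K$ is a power of $L$, $T\subset[0,K^2)$ is regular, $\Theta$ is a set of $K^{-1}$-adic cubes in a bounded subset of $\R^r$, and each $F_\theta$ is a solution with frequencies within $O(1/K)$ of $\theta$. This will be proved in Section~\ref{decsec}. For $d=1$ it follows from \cite{BD}.

\begin{lemma}\label{planes}
Suppose that $\mathrm D(r)$ holds. Then \eqref{dec} holds for solutions on $\R^{n+1}$, with $N\#\Theta$ in place of $\#\Theta$, provided that each cube lies within $O(1/K)$ of one of $N$ given $r$-planes.
\end{lemma}

\begin{proof}
If $N=1$, a rotation and a Galilean transformation make the transverse frequencies $O(1/K)$. Expand the transverse evolution in its power series, apply $\mathrm D(r)$ for each fixed transverse position, and use Bernstein's inequality.

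In general, let $K_1\simeq K^{1/M}$ with $M$ large, and assign each cube to one plane. At a cost $K_1^C$, we may suppose that the planes are parallel up to angle $1/K_1$. Assign each plane to one of a family of parallel slabs of width $1/K_1$, and group the cubes according to their slab and the $K_1^{-1}$-adic cube containing them. By pigeonholing, there are $N_1$ slabs, each with $\simeq N'$ planes and $\simeq m_1$ groups, and each group has $\simeq m'$ cubes.

Interpolation between $L^2$ and $L^\infty$ separates the slabs at a cost $N_1^{p_r-2}=N_1^{4d/r}$. On each time interval of length $K_1^2$, the case $N=1$ separates the groups at a cost $K_1^{2d+\eps}m_1^{2d/r}$. After parabolic rescaling, induction on the number of scales treats each group at a cost $(K/K_1)^{2d+\eps}(N'm')^{2d/r}$. Finally $N_1^2m_1N'm'\lesssim N\#\Theta$, and the pigeonholing costs $(\log K)^{O(M)}$ in all.
\end{proof}

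Fix $J$ and a small $\eta>0$, and let $K$ be a sufficiently large power of $L$. Constants may now depend on $J$, and $\lessapprox$ allows a factor $K^{C\eta}$. Logarithms and Shannon entropies $H$ are taken to base $K$.

Let $T\subset[0,K^{2J})$ be regular. Let $F=\sum F_\theta$, where $\theta$ runs over the $K^{-J}$-adic cubes in $[0,1)^n$ and $F_\theta$ is a solution with frequencies in $C\theta$, bounded by $K^C$ on $\R^n\times[0,K^{2J}]$. For larger cubes, $F_\theta$ denotes the corresponding partial sum. Suppose that $|F|\simeq A_0\ge K^{-C}$ on a set $X\subset B(0,K^C)\times T$ that has at most one point over each unit lattice cube at each time.

A \emph{tube of level $i$} is a triple $W=(\theta,I,Q)$ consisting of a $K^{-i}$-adic cube with corner $\xi_\theta$, a $K^{2i}$-adic interval meeting $T$ with left endpoint $t_I$, and a $K^i$-adic cube. Let $\psi_Q$ be a Schwartz partition of unity adapted to these cubes, with Fourier support in $B(0,K^{-i})$. Let $F_W$ be the solution equal to $\psi_QF_\theta$ at time $t_I$, and put $A(W)=\|F_W(\cdot,t_I)\|_\infty$. For $t\in I$ we have $|F_W|\lesssim A(W)$, and $F_W$ is negligible outside the $K^\eta$-dilate of $Q+(t-t_I)\xi_\theta$. If $A(W)\ge K^{-C}$, there is a point $x_W\in K^\eta Q$ with $|F_\theta(x_W,t_I)|\gtrsim A(W)$. At level zero we identify the points of $X$ with tubes and use those points instead.

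The \emph{slice} of $W$ is $\Sigma=(\theta,I,Q^*)$, where $Q^*\supset Q$ is $K^{i+1}$-adic. A \emph{parent} of $W$ is a tube $(\theta',I',Q')$ of level $i+1$ with $\theta'\subset\theta$ and $I'\supset I$, such that $Q'+(t_I-t_{I'})\xi_{\theta'}$ is within $CK^{i+1+\eta}$ of $Q^*$. The parents depend only on the slice, and there are $\lessapprox1$ for each $\theta'$.

\begin{lemma}\label{chain}
There are families $\mathbb W_i$ of tubes of level $i$, with $\mathbb W_0=X$ and $A(W)\simeq A_i$ on $\mathbb W_i$ for $1\le i\le J$, and random tubes $W_i=(\theta_i,I_i,Q_i)\in\mathbb W_i$, each a parent of the previous one, with the following properties. Put
$$
a_i=\log(A_i^2/A_{i+1}^2),\qquad G_i=\log(\#\mathbb W_i\,A_i^2K^{ni}),\qquad\Delta_i=G_i-G_{i+1}.
$$
Then, after conditioning on any event of probability at least $(\log K)^{-C}$, and up to errors $O(\eta)$, we have $H(W_0)=\log\#X$ and:
\begin{itemize}
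\item[(a)] $\Delta_i\le H(I_i\mid W_{i+1})\le2d$.
\item[(b)] $a_i\le n-H(W_i\mid\Sigma_i)+H(\theta_{i+1}\mid W_0,\dots,W_i)$.
\item[(c)] Let $B_i$ consist of $\theta_i$, $I_{i+1}$ and the $K^{i+2}$-adic cube containing $Q_{i+1}$. Suppose that, for each value of $B_i$, the cubes $\theta_{i+1}$ that occur number $\lessapprox K^{N_0}$ and lie within $O(K^{-i-1})$ of $\lessapprox K^{N_r}$ planes of dimension $r$. If $r=0$, or if $\mathrm D(r)$ holds, then
$$
a_i\le N_0+N_r+r\big(1-\tfrac{\Delta_i}{2d}\big).
$$
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $W_0,\dots,W_i$ have been constructed, and that $W_i$ takes each value in $\mathbb W_i$ with comparable probability. For a family $\mathbb S$ of tubes of level $i+1$, let $F_{\mathbb S}(W)$ be the sum of $F_{W'}(x_W,t_I)$ over the parents $W'\in\mathbb S$ of $W$. The sum over all parents has size $\gtrsim A_i$, and those with $A(W')\le K^{-n-1}A_i$ contribute little. By pigeonholing, there is a family $\mathbb V$ on which $A(W')\simeq A_{i+1}$, such that
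\begin{equation}\label{big}
|F_{\mathbb V}(W)|\gtrsim A_i/\log K
\end{equation}
for a proportion $\gtrsim1/\log K$ of $\mathbb W_i$.

Let $m(\Sigma)$ be the number of parents of $\Sigma$ in $\mathbb V$. When it is nonzero, choose $W_{i+1}$ uniformly among them, independently of everything else. Call $\mathbb S\subset\mathbb V$ \emph{negligible} if $|F_{\mathbb S}(W)|\le K^{-2\eta}A_i$ for all but a proportion $K^{-2\eta}$ of $\mathbb W_i$. If some negligible $\mathbb S$ contains $W_{i+1}$ with probability at least $K^{-\eta}$, delete it from $\mathbb V$ and choose again. Each deletion lowers $\E\ln(1+m(\Sigma_i))$ by at least $K^{-\eta}/2$. Thus we stop after $O(K^\eta\ln K)$ deletions, with \eqref{big} still valid for a proportion $\gtrsim1/\log K$. Condition on \eqref{big}, and then on the dyadic size of the probability of the value of $W_{i+1}$. This defines $\mathbb W_{i+1}$. All later conditionings multiply probabilities by at most a power of $\log K$.

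At time $t_I$, orthogonality shows that the number of $W\in\mathbb W_i$ in a slice $\Sigma$ that satisfy \eqref{big} is
$$
\lessapprox K^nm(\Sigma)A_{i+1}^2/A_i^2.
$$
Since $H(\theta_{i+1}\mid W_0,\dots,W_i)\ge\E\log m(\Sigma_i)-O(\eta)$, this gives (b). It also shows that each value of $(W_{i+1},I_i)$ has probability $\lessapprox K^nA_{i+1}^2/(\#\mathbb W_iA_i^2)$. Together with $H(W_{i+1})\le\log\#\mathbb W_{i+1}$ and the regularity of $T$, this gives (a).

For (c), the family $\mathbb S$ of values of $W_{i+1}$ that occur is not negligible. If $r=0$ we use the triangle inequality. Otherwise, group $\mathbb S$ according to $B_i$. Each $F_{\mathbb S}(W)$ involves $\lessapprox1$ groups. The Plancherel--P\'olya inequality and Lemma~\ref{planes}, rescaled, give
$$
\#\mathbb W_i\,A_i^{p_r}\lessapprox\sum_{W\in\mathbb W_i}|F_{\mathbb S}(W)|^{p_r}\lessapprox K^{2d}K^{(N_0+N_r)2d/r}\,\#\mathbb W_{i+1}A_{i+1}^{p_r}K^n.
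$$
Taking logarithms gives (c).
\end{proof}

\subsection*{The random line}
We will apply the lemma along a sequence with $J\to\infty$, choosing $\eta$ so that all errors are at most $J^{-2}$, and with $J$ eventually divisible by each power of two. Put $R=K^{2J}$. Let $(Rx,Rt)$ be the point $W_0$, let $\xi$ be the corner of $\theta_J$, and let $\ell(s)=x+(s-t)\xi$. Write $[\,\cdot\,]_u$ for rounding down to the grid of spacing $R^{-u}$. For $u,p\in\frac1{2J}\Z$ define the random tube
$$
\Box(u,p)=\big([\xi]_u,\ [t]_p,\ [\ell([t]_p)]_{u+p}\big).
$$
We say that one variable \emph{determines} another if it leaves $\lessapprox1$ possibilities. For $u=i/2J$, the tubes $W_i$ and $\Box(u,1-2u)$ determine each other, as do $B_i$ and $\Box(u,1-2u-1/J)$. Also,
\begin{equation}\label{det}
\Box(u',p')\text{ and }[t]_p\text{ determine }\Box(u,p)\quad\text{if }u\le u'\text{ and }u+p\le u'+p'.
\end{equation}

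We make one further conditioning. For each $r$, $u<u'$ and $p$, and each value of $\Box(u,p)$, successively remove the $R^{-u'}$-neighbourhood of an $r$-plane that carries the most remaining conditional probability of $\xi$. Label each outcome by the dyadic size of the mass removed with it. Label it also by the dyadic size of the probability of its value of each variable $(\Box(u,p),[t]_{p'})$. Condition on the most likely list of labels. We obtain numbers $N_r(u,u';p)$ such that:
\begin{itemize}
\item[(N1)] given $\Box(u,p)$, the point $\xi$ is within $R^{-u'}$ of one of $\lessapprox R^{N_r(u,u';p)}$ planes of dimension $r$;
\item[(N2)] any $r$-plane chosen as a function of $\Box(u,p)$ is within $O(R^{-u'})$ of $\xi$ with probability $\lessapprox R^{-N_r(u,u';p)}$.
\end{itemize}

Let $u=u_0<\dots<u_m$. Suppose that, on an event of probability $\gtrsim1$, a variable $Z$ takes at most $R^h$ values for each value of $\Box(u,p)$, and specifies for each $i$ an $r_i$-plane within $O(R^{-u_{i+1}})$ of $\xi$. Then
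\begin{equation}\label{count}
h\ge\sum_iN_{r_i}(u_i,u_{i+1};p)-o(1).
\end{equation}
Indeed, condition on the event and apply the chain rule to the mutual information $I(Z;[\xi]_{u_m}\mid\Box(u,p))\le h\log R$. The $i$th term is conditional on $\Box(u,p)$ and $[\xi]_{u_i}$. By (N2), the $i$th plane of a conditionally independent copy of $Z$ passes near $\xi$ with probability $\lessapprox R^{-N_{r_i}}$, whereas that of $Z$ always does. By data processing the term is at least $N_{r_i}\log R$, up to the allowed error.

From now on scales are dyadic rationals, entropies are taken to base $R$, and we pass to a subsequence along which all these quantities converge. We keep the same notation for the limits. By \eqref{count}, $N_r(\cdot,\cdot;\bar p)$ is superadditive, so it has a derivative $N_r(u;\bar p)$ in the sense of \eqref{diff}. These satisfy $0\le N_r-N_{r+1}\le1$ and $N_n=0$. Let $\widetilde N$ be the convex minorant of $r\mapsto N_r(u;\bar p)$, and define the \emph{slopes}
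$$
\nu_j(u;\bar p)=\widetilde N_{j-1}-\widetilde N_j,\qquad1\ge\nu_1\ge\dots\ge\nu_n\ge0.
$$

Let $\lambda:[0,1/2]\to[0,1]$ be the weak limit of the step functions with values $\lambda_i=\min\{1,1-\Delta_i/2d\}$ at $u=i/2J$, and put $\tau(p)=1-\lambda(\frac{1-p}2)$. By Lemma~\ref{chain}(a), \eqref{det} and the chain rule,
\begin{equation}\label{time}
H\big([t]_{p''}\mid\Box(u,p),[t]_{p'}\big)\ge d\int_{p'}^{p''}\tau,\qquad p\le p'<p''\le1-2u.
\end{equation}
If $u=i/2J$ and $2u+\bar p\le1-1/J$, then $B_i$ determines $\Box(u,\bar p)$. Writing $N_r^i=2J\,N_r(u,u+\frac1{2J};\bar p)$, Lemma~\ref{chain}(c) and (N1) give
\begin{equation}\label{step}
a_i\le N_0^i+N_r^i+r\lambda_i+O(J^{-2})
\end{equation}
whenever $r=0$ or $\mathrm D(r)$ holds. The truncation in $\lambda_i$ is harmless because $N_0^i\le N_r^i+r$, up to the same error. By (N2), $N_0^i$ is at most the entropy, to base $K$, of $\theta_{i+1}$ given $\Box(u,p)$, for any $p\le\bar p$ and again up to the same error.

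\section{The entropy lemma}

Let $\eps$ be a small power of two and let $\delta=R^{-\eps}$. We always let $R\to\infty$ before $\eps\to0$. A \emph{block} is a pair $(u,p)\in\eps\Z^2$. For a block we write $\Box=\Box(u,p)$ and
$$
\hat t=R^p([t]_{p+\eps}-[t]_p),\qquad\hat\xi=R^u([\xi]_{u+\eps}-[\xi]_u),\qquad\hat x=R^{u+p}[\ell([t]_p)]_{u+p+\eps},
$$
and $\hat y=\hat x+[\hat t\hat\xi]_\eps$. Then $(\Box,\hat\xi,\hat x)$ is equivalent to $\Box(u+\eps,p)$, and $(\Box,\hat t,\hat y)$ is equivalent to $\Box(u,p+\eps)$. Put
\begin{align*}
\chi(u,p)&=H(\hat y\mid\Box,\hat t),& m(u,p)&=I(\hat t;\hat\xi,\hat x\mid\Box),\\
h(u,p)&=H(\hat t\mid\Box)\le d\eps,& m'(u,p)&=I(\hat\xi;\hat t,\hat y\mid\Box).
\end{align*}
We have $m(u,p)=h(u,p)-h(u+\eps,p)$, and similarly $m'$ telescopes in $p$. Thus the sum of $m+m'$ over all blocks is $O(1)$. Integrating and summing over $\eps$, we find that for almost every point $(u,p)$,
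\begin{equation}\label{sticky}
m+m'=o(\eps)\quad\text{for all blocks within }10\eps\text{ of }(u,p).
\end{equation}

For $0<u<1/2$, let $\bar p(u)$ be the power of two in $[\frac12-u,1-2u)$, and write $\nu_j(u)=\nu_j(u;\bar p(u))$. Define
$$
b_j(q)=\operatorname*{ess\,sup}\big\{\min\{1,\nu_j(u)+\tau(q-u)\}:0<u<q,\ \nu_j(u)>0,\ \tau(q-u)>0\big\},
$$
with value zero if the set of such $u$ is null. Let $S$ be the limit of $\sum_pH([t]_{p+1/2J}\mid\Box(\frac12-p,p))$, where $p$ runs over $\frac1{2J}\Z\cap[0,\frac12)$.

\begin{lemma}\label{entropy}
{\rm(a)} For almost every $(u,p)$, if $\nu_n(u;\bar p)+\tau(p)>1$ for some dyadic rational $\bar p\in(p,1-2u)$, then $\chi=n\eps+o(\eps)$ for all blocks within $10\eps$ of $(u,p)$.

{\rm(b)} For all dyadic rationals $q_0\in[0,1/2]$,
$$
\sum_{j=1}^n\int_{q_0}^{1/2}b_j\le H(\Box(0,\tfrac12))-H(\Box(0,q_0))+dq_0-S.
$$
\end{lemma}

\begin{proof}
For a class $\mathcal P$ of measures, let $\rho(Y|Z;\mathcal P)$ be the infimum of the expected relative entropy $\E\,D(\operatorname{law}(Y|Z)\,\|\,\mu_Z)$ over all choices $\mu_Z\in\mathcal P$, normalised like $H$. If $\mathcal P$ is convex, then
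\begin{equation}\label{rho}
\rho(Y|Z;\mathcal P)\le\rho(Y|Z,Z';\mathcal P)\le\rho(Y|Z;\mathcal P)+I(Y;Z'\mid Z).
\end{equation}
If it is also translation invariant, we may shift $Y$ by a function of $Z$, or by a variable with boundedly many values, without changing the limit.

\emph{Step 1: reference measures.} Fix a typical point, a dyadic rational $\bar p$ as in (a), and $\eta>0$. Let $\nu$ and $\tau$ be positive and strictly smaller than the values of $\nu_j(\cdot\,;\bar p)$ and $\tau(\cdot)$ there. We claim that, for small $\eps$ and all blocks $(u,p)$ within $10\eps$ of the point,
\begin{equation}\label{refs}
\rho(\hat t\,|\,\Box;\mathcal T(\tau,\eta))=0\quad\text{and}\quad\rho(\hat\xi\,|\,\Box;\mathcal M(j,\nu,\eta))=0.
\end{equation}
Let $M\gg n/\eta$ be a power of two, and split $\hat t$ into $M$ consecutive digits of equal length. By \eqref{time}, Lebesgue differentiation and our conditioning on labels, with probability $1-o(1)$ each digit has conditional probability at most $\delta^{d\tau/M}$, given $\Box$ and the earlier digits. Keep half of the mass of each such value, and spread the remaining mass uniformly over the $\delta^{-d/M}$ values allowed by $T$. The resulting measure belongs to $\mathcal T(\tau,\eta)$ and proves the first assertion.

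For the second, choose $k\ge j$ such that $\widetilde N_k=N_k$ and $\nu_k=\nu_j$. Then
\begin{equation}\label{vertex}
N_l-N_k\ge\nu(k-l),\qquad l<k.
\end{equation}
Let $\Pi$ be a $k$-plane near $\xi$ from the family in (N1) for $(u,u+\eps;\bar p)$, and condition on $\Box(u,\bar p)$ and $\Pi$. For each $l<k$ and $s\in\{1/M,\dots,1\}$, successively remove the $\delta^s$-neighbourhoods of $l$-planes in which $\hat\xi$ has remaining probability at least $\delta^{s\nu(k-l)-\eta/2}$. If the removed event for some $(l,s)$ had probability $\gtrsim1$, then \eqref{count} would give
$$
N_l(u,u+s\eps;\bar p)+N_k(u+s\eps,u+\eps;\bar p)\le N_k(u,u+\eps;\bar p)+\eps\big(s\nu(k-l)-\eta/2\big).
$$
For small $\eps$ this contradicts \eqref{diff} and \eqref{vertex}. Thus, outside an event of probability $o(1)$, the remaining conditional law is $\nu$-diffuse in the rescaled plane $\Pi$. Average it with the uniform measure on the $\delta$-grid, which also belongs to $\mathcal M(j,\nu,\eta)$. The second assertion now follows from \eqref{rho}, since $\Box(u,\bar p)$ determines $\Box$.

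\emph{Step 2: a random walk.} Let $\mathcal P$ be a convex, translation invariant class of probability measures on $\delta\Z^n$, and abbreviate $\rho(u,p;\mathcal P)=\rho(\hat y\,|\,\Box,\hat t;\mathcal P)$. Fix $N$, and consider the laws $\mathcal G$ of the sums
$$
\sum_{l=1}^{2N}\big([t_l\xi_l]_\eps-[t_{l-1}\xi_l]_\eps\big).
$$
Here the even $t_l$ are fixed in $[0,1]$, while the odd $t_l$ and the $\xi_l$ are independent, with laws $\sigma\in\mathcal T(\tau,\eta)$ and $\mu\in\mathcal M(j,\nu,\eta)$ respectively. Let $\mathcal P'$ be the convex hull of the convolutions of elements of $\mathcal P$ with such laws. We claim that, for the blocks of Step 1,
\begin{equation}\label{upgrade}
\rho(u,p;\mathcal P')\le\rho(u,p;\mathcal P)+2N(m+m').
\end{equation}
Condition on $\Box$, and let $\sigma,\mu$ be the measures from \eqref{refs}. Consider the Markov kernel $\mathcal K$ that sends $(t,y)$ to $(t',y-[t\xi]_\eps+[t'\xi]_\eps)$, where $\xi$ and $t'$ are independent with laws $\mu$ and $\sigma$. Let $\Lambda$ be any reference law for $(\hat t,\hat y)$. Adjoining $\hat\xi$ on one side and $\mu$ on the other increases the relative entropy by $m'$ on average. Passing to $(\hat\xi,\hat x)$ does not increase it. Adjoining $\hat t$ and $\sigma$ then increases it by $m$, and passing to $(\hat t,\hat y)$ does not increase it. Thus replacing $\Lambda$ by $\Lambda\mathcal K$ costs at most $m+m'$.

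Start from the law $\Lambda$ with first marginal $\sigma$ and near-optimal conditional laws in $\mathcal P$. The conditional laws of $\Lambda\mathcal K^{2N}$, given the final time, lie in $\mathcal P'$. This proves \eqref{upgrade}.

Without the rounding, the Fourier transform of each pair of consecutive summands, at $\zeta/\delta$, is bounded by
$$
\sup_{t_0}\int\big|\widehat\mu\big((t-t_0)\zeta/\delta\big)\big|^2d\sigma(t)\le\Phi_{\sigma,\mu}(\zeta)^{1/2}.
$$
The rounding moves the sum by $O(N\delta)$. Now take one law $\mathcal G_j$ for each $j\in\mathcal J$, with parameters as in Lemma~\ref{key} and $N\ge2n/\eta$. By Fourier inversion, every atom of their convolution has mass
\begin{equation}\label{atom}
\lesssim_N\int_{B(0,1)}\prod_{j\in\mathcal J}\Phi_{\sigma_j,\mu_j}(\zeta)^{N/2}\,d\zeta\lesssim\delta^{\,b_1+\dots+b_n-\kappa}.
\end{equation}
If all atoms of all measures in $\mathcal P$ are $\lesssim\delta^b$, then $\chi\ge b\eps-\rho(u,p;\mathcal P)$. Starting from the class of all measures, for which $\rho=0$, and taking $\mathcal J=\{n\}$, we obtain (a) from \eqref{sticky}, \eqref{upgrade} and \eqref{atom}.

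\emph{Step 3: antidiagonals.} The variable $\hat y$ of the block $(u+\eps,p-\eps)$, given its $(\Box,\hat t)$, is the variable $\hat x$ of the block $(u,p)$, given its $(\Box,\hat\xi)$. This holds up to a known shift and boundedly many possibilities. Adjoining $\hat t$ and then forgetting $\hat\xi$, we see from \eqref{rho} that
\begin{equation}\label{transport}
\rho(u,p;\mathcal P)\le\rho(u+\eps,p-\eps;\mathcal P)+m(u,p).
\end{equation}
For $q\in\eps\Z$ put $Y(q)=\chi(0,q)+\sum_{u+p=q}m(u,p)\ge0$.

Fix a typical $q<1/2$. For each $j$ with $b_j(q)>0$, choose a typical $u_j$ that nearly attains the essential supremum. Let $q_\eps$ be $q$ rounded down to $\eps\Z$. Move from the block $(q_\eps,0)$ to $(0,q_\eps)$ using \eqref{transport}, starting from the class of all measures. At the block containing $u_j$, apply \eqref{upgrade} with $\bar p=\bar p(u_j)$. By \eqref{sticky} and \eqref{atom},
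$$
\liminf_{\eps\to0}Y(q_\eps)/\eps\ge\sum_jb_j(q).
$$
On the other hand, $\chi(0,q)=H(\Box(0,q+\eps))-H(\Box(0,q))-h(0,q)$, and the terms $m$ telescope in $u$. Summing over $q_0\le q\le\frac12-2\eps$ gives
$$
\sum_qY(q)\le H(\Box(0,\tfrac12))-H(\Box(0,q_0))+\sum_{p<q_0}h(q_0-p,p)-\sum_{p\le\frac12-2\eps}h(\tfrac12-\eps-p,p).
$$
The first sum on the right is at most $dq_0$. By \eqref{det} and the chain rule, the second is at least $S-O(\eps)$. Fatou's lemma gives (b).
\end{proof}

\section{The decoupling lemma}\label{decsec}

\begin{lemma}\label{declemma}
$\mathrm D(n)$ holds for all $n\ge1$.
\end{lemma}

\begin{proof}
Suppose that $\mathrm D(r)$ holds for $r<n$, and that $\mathrm D(n)$ fails by a fixed power. We may take the scale in \eqref{dec} to be $K^J=R^{1/2}$, with $J$ a large power of two. As the waves travel with bounded speed, we may localise the data to a ball of radius $R$. Normalise so that $\sum_\theta\|F_\theta(\cdot,0)\|_{p_n}^{p_n}=1$. By pigeonholing, we find a set $X$ as in Section~\ref{wave} with
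\begin{equation}\label{fail}
\#X\,A_0^{p_n}\ge R^{d+c}(\#\Theta)^{2d/n},
\end{equation}
where $c>0$ is independent of $J$. We also have $\#\mathbb W_JA_J^{p_n}K^{nJ}\lesssim1$.

Let $w$ be the weak limit of $w_i=\max\{-n,\ a_i-H_K(\theta_{i+1}\mid\theta_i)\}$, where the subscript indicates the base. It suffices to prove that $w\le n\lambda$ almost everywhere. Indeed, summing in $i$ then gives
$$
\log_K(A_0^2/A_J^2)\le\log_K\#\Theta+nJ-\tfrac n{2d}(G_0-G_J)+o(J),
$$
and on multiplying by $2d/n$ this contradicts \eqref{fail}.

Let $\mathcal U=\{w>n\lambda\}$. By \eqref{step} and superadditivity, $w\le N_r(u;\bar p)+r\lambda$ for $r<n$ and $\bar p<1-2u$. Hence, almost everywhere on $\mathcal U$,
\begin{equation}\label{slope}
\nu_n(u;\bar p)=\min_{r<n}\frac{N_r(u;\bar p)}{n-r}\ge\nu(u):=\min_{r<n}\frac{w(u)-r\lambda(u)}{n-r}>\lambda(u).
\end{equation}

Next we claim that, for each dyadic interval $\mathcal I$ compactly contained in $(0,1/2)$ and each small positive $\omega\in\eps\Z$,
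\begin{equation}\label{diag}
\int_{\mathcal I}w\le n|\mathcal I|-\sum_{u\in\mathcal I\cap\eps\Z}\chi(u-\omega,\,1-2u+\omega-\eps)+n\omega.
\end{equation}
For $v=i/2J$ write $v^+=(i+1)/2J$, and put $\beta_v=I([\xi]_{v^+};W_0\mid[\xi]_v)\le n/2J$. By Lemma~\ref{chain}(b), up to negligible errors,
\begin{equation}\label{micro}
w_i/2J\le n/2J-H(W_i\mid\Sigma_i)-\beta_v.
\end{equation}
For the block indexed by $u$ in \eqref{diag}, put $Z_u=(\Box,\hat t)$ and $Z_u'=(Z_u,\hat y)$. Thus $Z_u$ gives the time to accuracy $R^{2u-\omega-1}$ and the position to accuracy $R^{u+\eps-1}$, while $Z_u'$ refines the position to accuracy $R^{u-1}$.

Let $u\le v<u+\eps$. Given $Z_u$ and $[\xi]_v$, the tube $W_i$ and its slice $\Sigma_i$ are equivalent to this position, to accuracies $R^{v-1}$ and $R^{v^+-1}$. Since conditioning reduces entropy, the chain rule gives
$$
\sum_{u\le v<u+\eps}H(W_i\mid\Sigma_i)\ge\chi-I(Z_u';[\xi]_{u+\eps}\mid Z_u).
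$$
The last mutual information is the sum over $u-\omega\le v<u+\eps$ of
$$
H([\xi]_{v^+}\mid[\xi]_v,Z_u)-H([\xi]_{v^+}\mid[\xi]_v,Z_u').
$$
Fix $v$. For the relevant $u$, the pair $([\xi]_v,Z_{u-\eps})$ determines $Z_u'$, and so does $([\xi]_v,W_0)$. These differences therefore telescope in $u$, to at most $\beta_v$. The values of $v$ to the left of $\mathcal I$ contribute at most $n\omega$. Summing \eqref{micro} now gives \eqref{diag}.

Average \eqref{diag} over $\omega\in[\omega_0,2\omega_0]$ and let $\eps\to0$. Since $\tau(1-2u-\omega)=1-\lambda(u+\omega/2)$, Lemma~\ref{entropy}(a), \eqref{slope} and Fatou's lemma give
$$
\int_{\mathcal I}w\le n|\mathcal I|-\frac n{\omega_0}\int_{\omega_0}^{2\omega_0}\big|\{u\in\mathcal I\cap\mathcal U:\lambda(u+\omega/2)<\nu(u)\}\big|\,d\omega+O(\omega_0).
$$
Translation is continuous in measure, so letting $\omega_0\to0$ gives $\int_{\mathcal I}w\le n|\mathcal I\setminus\mathcal U|$. Thus $w\le0$ almost everywhere on $\mathcal U$, and $\mathcal U$ must be null.
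\end{proof}

\section{Proof of Theorem~\ref{main}}\label{suff}

We need the following version of the addition theorems of Mann and Macbeath.

\begin{lemma}\label{mann}
Let $\Lambda,\nu,g:[0,1/2]\to[0,1]$ be measurable, with $\int_0^p\Lambda\le\bar\lambda p$ for all $p$, where $\bar\lambda<1$. Suppose that
$$
\Lambda(q-u)\ge\min\{1,\nu(u)+g(q)\}\quad\text{for almost all }u<q\text{ with }\nu(u)g(q)>0.
$$
If $v=\operatorname{ess\,inf}\{\nu>0\}$ is less than $v'=\operatorname{ess\,sup}\{g>0\}$, then $\int_v^{v'}(\nu+g)\le\bar\lambda(v'-v)$.
\end{lemma}

\begin{proof}
Let $A=\{\nu>0\}$ and $B=\{g>0\}$. After deleting null sets, the hypothesis holds for each $u\in A$ and almost every $q$, and for each $q\in B$ and almost every $u$. Thus, if $x\le y\le z$ with $y\in A$ and $z\in B$,
\begin{equation}\label{run}
\int_x^y\nu+\int_y^zg\le\int_{z-y}^{z-x}\Lambda+\int_0^{z-y}\Lambda\le\bar\lambda(z-x).
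\end{equation}
At a point of $A\cap B$ where both functions are approximately continuous, the hypothesis gives $\Lambda(p)\ge\min\{1,\nu+g\}-o(1)$ for almost all small $p$. Hence $\nu+g\le\bar\lambda$ almost everywhere on $A\cap B$.

Take $x\in A$ near $v$ and $z\in B$ near $v'$. Approximate $A\setminus B$, $B\setminus A$ and $A\cap B$ within $[x,z]$ by compact subsets whose union contains $x$ and $z$. The union splits into finitely many consecutive runs, each contained in one of the three subsets.

On runs in $A\cap B$ use the pointwise bound. A run in $A\setminus B$ is followed either by a run in $B\setminus A$ or by a point of $A\cap B$, and we apply \eqref{run} to the two together. Each remaining run in $B\setminus A$ is preceded by a point of $A\cap B$, and we apply \eqref{run} starting from that point. The intervals used have disjoint interiors, and the lemma follows.
\end{proof}

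\subsection*{Sufficiency}
By the continuity of $s_n$ we may increase $d$ slightly if $d<1$. We can then choose $L$ such that $L^d$ is an integer and each $L$-adic interval has at most $L^d$ children meeting $E$. It suffices to prove that, for all $\gamma_1>2s_n(d)$,
\begin{equation}\label{goal}
\sum_{(x,t)\in X}|F(x,t)|^2\lesssim R^{\gamma_1}\|F(\cdot,0)\|_2^2.
\end{equation}
Here $F$ has frequencies in $[0,1)^n$, the set $T\subset[0,R)$ is regular, and $X\subset B(0,R)\times T$ has at most one point over each unit lattice cube.

Indeed, consider data with frequencies of size $R$, a power of $L$, and an $L$-adic time interval $I$ of length $1/R$. After rescaling, the integer parts of the times in $E\cap I$ lie in a regular set. A Taylor expansion in time, and reflections in frequency, show that \eqref{goal} bounds the maximal function over $E\cap I$. On $B(0,1)\times I$, the solution depends, up to rapidly decaying errors, only on $\phi F(\cdot,t_I)$, where $\phi$ is a fixed bump function. The waves leave $\supp\phi$ in time $O(1/R)$, so almost orthogonality gives $\sum_I\|\phi F(\cdot,t_I)\|_2^2\lesssim\|F(\cdot,0)\|_2^2$. This is the time localisation of \cite{Lee}. Summing over $I$, and then over $R$, gives \eqref{max} for $s>\gamma_1/2$.

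Suppose that \eqref{goal} fails with a fixed power to spare, and let $\gamma_1>\gamma>2s_n(d)$. After pigeonholing the size of $F$, apply Lemma~\ref{chain} with $J_1$ levels, where $K^{2J_1}\simeq R$ and $\|F(\cdot,0)\|_2=1$. Then $G_0\ge2\gamma_1J_1$ and $G_{J_1}\le o(1)$. Keep only the first $J$ levels, where $J$ minimises $G_J+2\gamma J$, and redefine $R=K^{2J}$. We have
$$
G_i-G_J\ge2\gamma(J-i),\qquad0\le i\le J,
$$
and $J\gtrsim J_1$ because $\Delta_i\le2d+o(1)$. Decreasing $J$ by $o(J)$ gives the required divisibility and changes these inequalities by $o(J)$. In the limit,
\begin{equation}\label{frost}
\int_u^{1/2}\lambda\le\bar\lambda(\tfrac12-u),\qquad\bar\lambda:=1-\gamma/d<1.
\end{equation}

We now count. First, $2\gamma J\le G_0-G_J+o(J)$ says that
$$
\gamma\le\log_R\#X-\log_R\#\mathbb W_J+\frac1{2J}\sum_ia_i-\frac n2+o(1).
$$
Since $X$ has at most one point over each unit cube,
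$$
\log_R\#X\le H(\Box(0,q_0))+n(1-q_0)+o(1).
$$
Also $\log_R\#\mathbb W_J\ge H(\Box(\frac12,0))-o(1)$. Moving along the antidiagonal $u+p=\frac12$ in steps of $1/2J$, alternately adjoining a digit of $\xi$ and forgetting a digit of $t$, gives
$$
H(\Box(\tfrac12,0))=H(\Box(0,\tfrac12))+\sum_uH\big([\xi]_{u+1/2J}\mid\Box(u,\tfrac12-u)\big)-S+o(1).
$$
Use \eqref{step} with $\bar p=\bar p(u)$, which is available for all $r\le n$ by Lemma~\ref{declemma}. The terms $N_0^i$ are absorbed by the last sum. By superadditivity and \eqref{diff}, what remains of $\frac1{2J}\sum a_i$ is in the limit at most
$$
\int_0^{1/2}\min_r\big(N_r(u;\bar p(u))+r\lambda(u)\big)\,du=\sum_{j=1}^nD_j,\qquad D_j:=\int_0^{1/2}\min\{\nu_j,\lambda\}.
$$
Combining this with Lemma~\ref{entropy}(b), we obtain
\begin{equation}\label{account}
\gamma\le\frac n2-(n-d)q_0+\sum_{j=1}^n\Big(D_j-\int_{q_0}^{1/2}b_j\Big).
\end{equation}
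By continuity this holds for all $q_0\in[0,1/2]$.

Let $v_j=\operatorname{ess\,inf}\{\nu_j>0\}$, with $v_j=1/2$ if this set is null, so that $v_1\le\dots\le v_n$. By \eqref{frost} and the definition of $b_j$, Lemma~\ref{mann} applies to $\Lambda=1-\tau$, $\nu=\nu_j$ and $g=1-b_j$. Let $v_j'$ be the larger of $v_j$ and $\operatorname{ess\,sup}\{b_j<1\}$. Use the lemma on $[v_j,v_j']$, and \eqref{frost} on $[v_j',1/2]$. This gives
$$
D_j+\int_{v_j}^{1/2}(1-b_j)\le\bar\lambda(\tfrac12-v_j).
$$
Take $q_0=v_n$ in \eqref{account}. Bounding the right-hand side of the last display by $\bar\lambda/2$ when $j<n$, we find that
$$
\gamma\le\frac n2-(n-d)q_0+(n-1)\frac{\bar\lambda}2-(n-\bar\lambda)(\tfrac12-q_0).
$$
This is affine in $q_0$, so it holds either with $q_0=0$ or with $q_0=1/2$. These give, respectively,
$$
\gamma\le\frac{dn}{n+2d}\qquad\text{or}\qquad\gamma\le\frac{d(n-1+d)}{n-1+2d}.
$$
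Both contradict $\gamma>2s_n(d)$, which proves (ii).

\subsection*{Necessity}
Suppose that $\Omega\subset B(0,C)$, $X\subset B(0,CR)$ and $T\subset R^2E\cap[0,R]$ satisfy $|\Omega||X|\gtrsim1$ and
\begin{equation}\label{phase}
x\cdot\xi-t|\xi|^2/2\in\Z+[-\tfrac1{10},\tfrac1{10}],\qquad(x,t,\xi)\in X\times T\times\Omega.
\end{equation}
Suppose also that, for each $t\in T$,
\begin{equation}\label{overlap}
\sum_{t'\in T}\int_{[1,2]^n}\big|X\cap(X+(t-t')\theta)\big|\,d\theta\le\Lambda|X|.
\end{equation}
The solution with $\widehat f=|\Omega|^{-1/2}\mathbf 1_{\Omega+\theta}$ has modulus $\gtrsim|\Omega|^{1/2}$ on $X+t\theta$ at each time $t\in T$, by Galilean invariance. By \eqref{overlap} and the Cauchy--Schwarz inequality, there is a $\theta$ for which $|\bigcup_t(X+t\theta)|\ge\#T\,|X|/\Lambda$. After rescaling, \eqref{max}, or even its weak-type version, therefore implies that
\begin{equation}\label{lower}
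R^{2s}\gtrsim\#T/\Lambda.
\end{equation}

Let $E$ be a Cantor set in base $b$, and let $R$ and $2N^2\le R$ be powers of $b$. Let $T$ consist of the points $R^2\sum_j\epsilon_jb^{-j}$, with $\epsilon_j\in D_j$ and $j$ restricted by $R<b^j\le R^2/2N^2$. Then $T\subset2N^2\Z$ and $\#T\simeq(R/N^2)^d$. An interval of length $\rho\ge N^2$ contains $O((\rho/N^2)^d)$ of these points. For $k\in\{n-1,n\}$ and small $c>0$, take
\begin{align*}
\Omega&=\big((N^{-1}\Z^k\cap B(0,1))+B(0,c/R)\big)\times[0,cR^{-1/2}]^{n-k},\\
X&=\big((N\Z^k\cap B(0,R))+B(0,c)\big)\times[0,R^{1/2}]^{n-k}.
\end{align*}
Expanding the phase gives \eqref{phase}, and $|\Omega||X|\simeq1$. For $t\ne t'$ we have $|t-t'|\gtrsim N$, so the integral in \eqref{overlap} is $O(N^{-k}|X|)$. It vanishes if $k=n-1$ and $|t-t'|>R^{1/2}$. Thus $\Lambda\lesssim1$ if we choose
$$
N^n\simeq(R/N^2)^d\quad\text{when }k=n,\qquad N^{n-1}\simeq(R^{1/2}/N^2)^d\quad\text{when }k=n-1.
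$$
Then $\#T$ is comparable to $R^{dn/(n+2d)}$ and $R^{d(n-1+d)/(n-1+2d)}$ respectively. Letting $R\to\infty$ in \eqref{lower} proves (i). \hfill$\Box$

\section{Proof of Theorem~\ref{quasi}}

If $\dim_{qA}E\le d$, then each interval of length $1/R$ rescales to give $O(R^{d+\eps})$ integer times. Conservation of mass gives \eqref{goal} for these times with any $\gamma_1>d$, and the sufficiency follows as before.

For the necessity, fix $J$ and let $c\ll J^{-3}$. For a large integer $M$, put $R=M^J$ and $A=M^{(1-d)/2}$. With integer digits, and sums over $0\le j<J$, define
\begin{align*}
\Omega_1&=\Big\{A^{-1}\sum i_jM^{-j}:0\le i_j\le A\Big\}+[0,c/R],\\
X_1&=\Big\{A\sum k_jM^j:0\le k_j\le cM/A\Big\}+[0,c],\\
T_J&=\Big\{2A^2\sum l_jM^j:0\le l_j\le cM/A^2\Big\}.
\end{align*}
Let $\Omega=\Omega_1^n$ and $X=X_1^n$, so that $|\Omega||X|\simeq_J1$ and $\#T_J\simeq_JR^d$. On expanding $x\cdot\xi$ and $t|\xi|^2/2$, the products of digits with a nonnegative power of $M$ are integers. All the other terms add up to $O(cJ^3)$. This gives \eqref{phase}.

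An interval of length $\rho\ge1$ meets $X_1$ in measure $\lesssim M\rho^{(1+d)/2}$, and contains $\lesssim M\rho^d$ points of $T_J$. Thus the integral in \eqref{overlap} is $\lesssim M^n|t-t'|^{-n(1-d)/2}|X|$ for $t\ne t'$. The assumption $d\le\frac n{n+2}$ says that $d\le n(1-d)/2$, so we may take $\Lambda\lesssim M^{n+1}\log R$. If $R^{-2}T_J\subset E$ and $M=M_J$ is large enough, then \eqref{lower} gives $2s\ge d-(n+2)/J$.

Finally, take $R_J=M_J^J$ increasing rapidly and $E=\bigcup_JR_J^{-2}T_J$. Letting $J\to\infty$ gives $s\ge d/2$. At scale $\rho$, the pieces with $R_J\ge1/\rho$ lie in $[0,\rho]$. There are $O(\log(2/\rho))$ other pieces, and each meets an interval $I$ in a set covered by
$$
O\big(M_J^2(|I|/\rho)^d\big)=O\big(\rho^{-2/J}(|I|/\rho)^d\big)
$$
intervals of length $\rho$. The pieces with $J\le4/\eps$ form a finite set. Hence $\dim_{qA}E\le d$. \hfill$\Box$

\end{document}
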